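\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{conjecture}[definition]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\TT}{\mathbf{T}}
\renewcommand{\AA}{\mathbf{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fd}{\mathfrak{d}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
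\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\stbt}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\numberwithin{equation}{section}

\title{Rationality of $L$-values for Artin twists of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Deligne's period conjecture, in its Galois-equivariant form, for the twist of a non-CM elliptic curve over $\QQ$ by any Artin representation with nilpotent image, and by any representation induced from a character of a totally imaginary solvable Galois field or of a Galois CM field. The main step is a relation between the periods of a weight 2 form and those of its cyclic base change, over fields of any signature. Such relations are usually deduced from the simultaneous non-vanishing of central values. We prove enough non-vanishing to obtain a power of the relation, and extract the root by $\ell$-adic approximation with forms of higher weight.
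\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Artin twists of elliptic curves}

Let $E/\QQ$ be an elliptic curve, with N\'eron periods $\Omega^+ \in \RR_{>0}$ and $\Omega^- \in i\RR_{>0}$. Let $\rho$ be an Artin representation of $G_\QQ$, and let $d^\pm$ be the dimensions of the eigenspaces of complex conjugation on $\rho$. The only critical point of $L(E,\rho,s)$ is the centre $s=1$. We set
\[
 \cL(E,\rho) = \frac{L(E,\rho,1)}{\tau(\det\rho)\,(\Omega^+)^{d^+}(\Omega^-)^{d^-}},
\]
where $\tau(\nu)$ is the Gauss sum of the primitive Dirichlet character with the same $L$-function as $\nu$. Deligne's conjecture \cite{Del} then takes the following form (see \cite{BD,DEW}).

\begin{conjecture}\label{conj}
The function $L(E,\rho,s)$ is entire, and $\sigma(\cL(E,\rho)) = \cL(E,\rho^\sigma)$ for all $\sigma \in \Aut(\CC)$. In particular, $\cL(E,\rho)$ lies in the field generated by the traces of $\rho$.
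\end{conjecture}

This statement underlies the equivariant refinements of the Birch--Swinnerton-Dyer conjecture. It is also needed to make sense of the interpolation formula for the non-commutative $p$-adic $L$-functions of \cite{CFKSV}.

For curves with complex multiplication one is led to Hecke $L$-values, for which Deligne's conjecture is a theorem of Kufner \cite{Kuf}. \emph{We assume throughout that $E$ does not have complex multiplication.}

\subsection{Periods and base change}

\begin{definition}
An extension $K/F$ is a \emph{cyclic tower} if it is obtained by a finite sequence of cyclic extensions of prime degree. A number field is \emph{admissible} if it is a cyclic tower over a totally real field.
\end{definition}

The curve $E$ is modular over every admissible field $K$. Hida \cite{Hi94} attaches to it a period $\Omega(K,\epsilon) \in \CC^\times/\QQ^\times$ for each family $\epsilon$ of signs at the real places, and shows that this period governs the values $L(E/K,\chi,1)$ for finite-order characters $\chi$ of signature $\epsilon$. Since $L(E/K,\chi,s) = L(E,\Ind_K^\QQ\chi,s)$, Conjecture \ref{conj} for these induced representations amounts to a formula for $\Omega(K,\epsilon)$ in terms of $\Omega^\pm$.

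If $K$ has complex places, the period is defined using a locally symmetric space which is not a Shimura variety, and there is no evident geometric link with $E$. The standard substitute is to compare $L$-values. If $K/F$ is cyclic of prime degree $p$, cut out by a character $\eta$, then the periods over $K$ and over $F$ can be compared provided that some character $\chi$ of $F$ satisfies
\begin{equation}\label{eq:simult}
 L(E/F,\chi\eta^a,1) \ne 0 \qquad\text{for all } a \in \ZZ/p.
\end{equation}
For modular forms of large weight one uses a non-central critical value, and the analogue of \eqref{eq:simult} is automatic. In weight 2 it is a non-vanishing problem for central values of twists of an $L$-function of degree $2p$ over $F$, and we know of no solution for general $F$.

\subsection{Known results}

Conjecture \ref{conj} is known in the following cases, given the modularity of $E$ \cite{BCDT}.
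\begin{itemize}
\item For $\rho$ of dimension 1, it follows from the theory of modular symbols; see \cite{Sh77}.
\item For $\rho$ odd of dimension 2, it follows from Shimura's work on Rankin convolutions \cite{Sh77} and the modularity of $\rho$ \cite{KW}.
\item Bouganis--Dokchitser \cite{BD} prove it for $\rho$ factoring through $\QQ(\mu_{p^n}, m^{1/p^n})$, with $p$ odd. They also prove that $\cL(E,\rho)$ is algebraic whenever $\rho$ is induced from a character of an imaginary \emph{abelian} field.
\end{itemize}
The last of these is the closest to the present work. Its restriction to abelian fields comes from \eqref{eq:simult}, which is deduced there from Rohrlich's theorem on Dirichlet twists \cite{Roh}.

\subsection{Our results}

We prove the period relation with no non-vanishing hypothesis. We write $\epsilon_K$ for the pullback of a signature $\epsilon$ to $K$.

\begin{theorem}\label{thm:periods}
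Let $F$ be admissible, and let $K/F$ be cyclic of prime degree $p$, cut out by $\eta$. For every signature $\epsilon$ of $F$ we have
\[ \Omega(K,\epsilon_K) = \prod_{a \in \ZZ/p} \Omega(F,\epsilon\cdot\sgn\eta^a) \quad\text{in } \CC^\times/\QQ^\times. \]
\end{theorem}

This leads to our main result.

\begin{theorem}\label{thm:main}
Conjecture \ref{conj} holds in each of the following cases.
\begin{enumerate}[(a)]
\item The image of $\rho$ is nilpotent.
\item $\rho = \Ind_K^\QQ\chi$, where $K$ is a totally imaginary cyclic tower over a totally real Galois extension of $\QQ$, and $\chi$ is any finite-order character of $G_K$. More generally, $\chi$ may be any Artin representation of $G_K$ with nilpotent image.
\item $\rho = \Ind_K^\QQ\chi$, where $K$ is a totally real cyclic tower over $\QQ$, and $\chi$ is a totally even or totally odd finite-order character.
\end{enumerate}
\end{theorem}

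Case (b) includes all totally imaginary solvable Galois fields and all Galois CM fields. There is no condition on the reduction of $E$, the ramification of $\rho$, or the analytic ranks of $E$ over subfields. For other fields and signatures we obtain algebraicity, with the Galois action determined only up to roots of unity.

\begin{theorem}\label{thm:alg}
Let $K$ be a cyclic tower over $\QQ$, or a totally imaginary admissible field. There is an $n \ge 1$ such that $\sigma(\cL(E,\rho))^n = \cL(E,\rho^\sigma)^n$ for all $\sigma \in \Aut(\CC)$ and all $\rho$ induced from finite-order characters of $K$. In particular, $\cL(E,\rho)$ is algebraic.
\end{theorem}

Taking $\chi = 1$ in Theorem \ref{thm:main} gives the rationality predicted by Birch and Swinnerton-Dyer.

\begin{corollary}\label{cor:bsd}
If $K/\QQ$ is solvable and Galois, with discriminant $d_K$ and signature $(r_1,r_2)$, then
\[ \frac{L(E/K,1)\sqrt{|d_K|}}{(\Omega^+)^{r_1+r_2}\,|\Omega^-|^{r_2}} \in \QQ. \]
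\end{corollary}

\begin{remark}
The untwisted case is the easiest one: if $L(E/K,1) \ne 0$, then $\chi = 1$ satisfies \eqref{eq:simult} at every step of the tower. A non-zero value $L(E/K,\chi,1)$ for general $\chi$ gives no such information.
\end{remark}

The proof of Theorem \ref{thm:periods} has two parts. In \S\ref{sect:nonvan} we observe that if $\eta$ is a $p$-th power, then $\chi$ can be chosen so that the $\chi\eta^a$ are all Galois conjugate, and \eqref{eq:simult} reduces to the non-vanishing of one value. The obstruction to being a $p$-th power is local, and at the finite places it disappears over an auxiliary extension. This proves a power of the period relation, so its two sides differ by an $n$-th root of a rational number $r$.

In \S\S\ref{sect:cong}--\ref{sect:roots} we approximate the newform of $E$ $\ell$-adically by forms of higher weight, for which the relation holds exactly. We deduce that $r$ is an $n$-th power in $\QQ_\ell$ for almost every ordinary prime $\ell$, and hence in $\QQ$. We do not prove \eqref{eq:simult} in general.

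\subsection{Connection with other works}

The use of Galois conjugation to spread non-vanishing goes back to Rohrlich \cite{Roh}. A different algebraic approach to simultaneous non-vanishing, over $\QQ$ and starting from a common non-vanishing twist, is developed in \cite{KN,FN}. Our congruences between weights use the technique of Hida \cite{Hi86} and Ash--Stevens \cite{AS}. Over imaginary quadratic fields, Barrera Salazar--Williams \cite{BW} vary the modular symbols of base-change forms in families in order to prove a $p$-adic Artin formalism. The use of quadratic base change to compare different signatures, as in \S\ref{sect:signs}, appears in the work of Hida \cite{Hi94} and Yoshida \cite{Yos}.

\section{Automorphic periods}

\subsection{Characters}

All number fields are subfields of $\overline{\QQ} \subset \CC$. We write $X(F)$ for the group of finite-order Hecke characters of $F$, identified with characters of $G_F$ compatibly with $L$-functions. The signature of $\chi$ is $\sgn\chi = (\chi_v(-1))_{v \text{ real}}$. By weak approximation, every signature is that of a character of order at most 2. For $K \supseteq F$ we put $\chi_K = \chi\circ N_{K/F}$.

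For $\nu \in X(\QQ)$ and $\sigma \in \Aut(\CC)$, let $e_\sigma(\nu) = \sigma(\tau(\nu))/\tau(\nu^\sigma)$. This is the value of $\nu^\sigma$ at the id\`ele in $\widehat{\ZZ}^\times$ given by the cyclotomic character of $\sigma$, so it is multiplicative in $\nu$. It follows that Conjecture \ref{conj} is stable under direct sums.

For $\chi \in X(F)$ we put $\nu_\chi = \det\Ind_F^\QQ\chi$. This is the product of the restriction of $\chi$ to $\AA_\QQ^\times$ with the character of $\QQ(\sqrt{d_F})$. So the usual Gauss sum $G(\chi)$ satisfies
\[ \sigma\big(G(\chi)\sqrt{d_F}\big) = e_\sigma(\nu_\chi)\,G(\chi^\sigma)\sqrt{d_F}. \]

We shall use the Grunwald--Wang theorem in the following form \cite[Chapter X]{AT}.

\begin{theorem}\label{thm:GW}
Let $F$ be a number field, and let $n \ge 1$ be an integer not divisible by $8$.
\begin{enumerate}[(i)]
\item An element of $F^\times$ which is an $n$-th power in almost all completions is an $n$-th power.
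\item Local characters of order dividing $n$, given at finitely many places, are the components of a global character of order dividing $n$.
\end{enumerate}
\end{theorem}

\subsection{Base change}

Let $f$ be the newform of $E$, of level $N$. More generally, let $g$ be a non-CM newform of even weight $k \ge 2$ and trivial character. It has a base change to every totally real field by Dieulefait \cite[Theorem 1.2]{Die}, and hence to every admissible field $K$ by Langlands \cite{Lan}. (Only \cite{Lan} is needed for cyclic towers over $\QQ$.) We denote this unitary representation of $\GL_2(\AA_K)$ by $\Pi_{g,K}$. It is cuspidal, since the Galois representations of $g$ are absolutely irreducible on all open subgroups \cite{Rib}.

By local-global compatibility \cite{Car,Tay}, for $\chi \in X(K)$ we have an equality of Euler products
\[ L(g/K,\chi,s) := L\big(\Pi_{g,K}\otimes\chi,\ s - \tfrac{k-1}{2}\big) = L(g\otimes\Ind_K^\QQ\chi,\ s). \]
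This function is entire, and we write $L(g/K,\chi)$ for its value at $s=1$. If $k \ge 6$, this value is non-zero: the functional equation relates it to the value at $s=k-1$, where the Euler product converges absolutely.

\subsection{Periods and non-vanishing}

The following is \cite[Theorem I]{Hi94}; see also the case $n=2$ of \cite[Theorem 1.1]{Rag}. We have rescaled the period by $\sqrt{d_K}$, and replaced the Gauss sum by its transformation law.

\begin{theorem}[Hida]\label{thm:hida}
For each admissible $K$ and each signature $\epsilon$ of $K$, there is an $\Omega_g(K,\epsilon) \in \CC^\times$ such that
\begin{equation}\label{eq:hida}
 \sigma\left(\frac{L(g/K,\chi)}{\Omega_g(K,\epsilon)}\right) = e_\sigma(\nu_\chi)\,\frac{L(g/K,\chi^\sigma)}{\Omega_g(K,\epsilon)}
\end{equation}
for all $\chi \in X(K)$ of signature $\epsilon$ and all $\sigma \in \Aut(\CC/\QQ(g))$.
\end{theorem}

We fix a choice of these periods. We drop the subscript when $g=f$, and the signature when $K$ is totally imaginary. Note that $L(f/K,\chi) \ne 0$ implies $L(f/K,\chi^\sigma) \ne 0$ for all $\sigma \in \Aut(\CC)$.

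Friedberg and Hoffstein \cite[Theorem A]{FH} show that a cuspidal representation of $\GL_2(\AA_K)$ which is not self-contragredient has infinitely many quadratic twists with non-zero central value, even if the twisting character is prescribed at finitely many places. Since $\Pi_{f,K}\otimes\theta$ has central character $\theta^2$, we obtain:

\begin{theorem}[Friedberg--Hoffstein]\label{thm:FH}
Let $K$ be admissible, and let $\theta \in X(K)$ satisfy $\theta^4 \ne 1$. Then there are quadratic characters $\kappa$ of any given signature with $L(f/K,\theta\kappa) \ne 0$.
\end{theorem}

Thus every signature supports a non-zero value, and $\Omega(K,\epsilon)$ is unique modulo $\QQ^\times$.

\subsection{Relations}

Let $\cA$ be the free abelian group on the pairs $(K,\chi)$, with $K$ admissible and $\chi \in X(K)$. Let $\cB$ be the free abelian group on the symbols $[K,\epsilon]$, and $\sgn: \cA \to \cB$ the obvious map. We define three subgroups:
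\begin{itemize}
\item $\cR \subset \cA$ is the kernel of the map $(K,\chi) \mapsto \Ind_K^\QQ\chi$ to virtual representations of $G_\QQ$;
\item $\cA^\circ \subset \cA$ is generated by the pairs with $L(f/K,\chi) \ne 0$;
\item $\cB^\circ = \sgn(\cR \cap \cA^\circ) \subset \cB$.
\end{itemize}
The group $\Aut(\CC)$ acts on $\cA$ by $(K,\chi)^\sigma = (K,\chi^\sigma)$, preserving $\cR$, $\cA^\circ$ and the map $\sgn$. Theorem \ref{thm:FH} shows that $\sgn(\cA^\circ) = \cB$.

We extend $\Omega_g$ multiplicatively to $\cB$, and write $\Omega_g(x)$ for $\Omega_g(\sgn x)$ if $x \in \cA$. Similarly we define $\nu_x$ for $x \in \cA$, and $L(g,x)$ whenever the values involved are non-zero. Then \eqref{eq:hida} holds with $x$ in place of $(K,\chi)$.

\begin{lemma}\label{lem:rel}
Let $x \in \cR$.
\begin{enumerate}[(i)]
\item If $x \in \cA^\circ$, then $\Omega(x) \in \QQ^\times$. Thus $\Omega(\cB^\circ) \subset \QQ^\times$.
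\item If $g$ has weight at least $6$, then $\Omega_g(x) \in \QQ(g)^\times$.
\item In all cases, $\Omega(x)$ is real.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), with $g=f$, and in (ii), we have $L(g,x) = L(g,x^\sigma) = 1$ and $\nu_x = 1$. So \eqref{eq:hida} says that $\Omega_g(x)$ is fixed by $\Aut(\CC/\QQ(g))$.

For (iii), apply \eqref{eq:hida} to complex conjugation and a non-zero value $L(f/K,\chi)$. Since $\overline{L(f/K,\chi)} = L(f/K,\overline{\chi})$, we find $\overline{\Omega(K,\epsilon)} = (-1)^{d^-}\Omega(K,\epsilon)$, where $d^- = d^-(\Ind_K^\QQ\chi)$ depends only on $[K,\epsilon]$. The additive extension of $d^-$ vanishes on $\cR$.
\end{proof}

For $K/F$ and $\epsilon$ as in Theorem \ref{thm:periods}, we set
\[ d(K/F,\epsilon) = [K,\epsilon_K] - \sum_{a \in \ZZ/p}[F,\epsilon\cdot\sgn\eta^a]. \]
This is the image of $(K,\chi_K) - \sum_a (F,\chi\eta^a) \in \cR$, for any $\chi$ of signature $\epsilon$. It lies in $\cB^\circ$ if some such $\chi$ satisfies \eqref{eq:simult}. Theorem \ref{thm:periods} asserts that $\Omega(d(K/F,\epsilon)) \in \QQ^\times$.

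\section{A power of the period relation}\label{sect:nonvan}

In this section $F$ is admissible, $K/F$ is cut out by a character $\eta$ of prime order $p$, and $\epsilon$ is a signature of $F$. Every extension of $F$ is given the pullback of $\epsilon$, which we omit from the notation.

\subsection{The case of a $p$-th power}

\begin{proposition}\label{prop:power}
If $\eta$ is a $p$-th power in $X(F)$, then \eqref{eq:simult} holds for some $\chi$ of signature $\epsilon$. Hence $d(K/F) \in \cB^\circ$.
\end{proposition}

\begin{proof}
Write $\eta = \xi^p$. Replacing $\xi$ by its $p$-primary part, we may suppose that it has order $p^2$. Choose $\theta \in X(F)$ of prime order $q \nmid 2p$. By Theorem \ref{thm:FH} there is a quadratic character $\kappa$ such that $\chi = \xi\theta\kappa$ has signature $\epsilon$ and $L(f/F,\chi) \ne 0$.

Given $a$, choose $\sigma \in \Aut(\CC)$ which fixes $\mu_q$ and acts on $\mu_{p^2}$ as the $(1+ap)$-th power. Then $\sigma$ fixes $\theta$ and $\kappa$, and $\xi^\sigma = \xi\eta^a$. So $\chi\eta^a = \chi^\sigma$, and $L(f/F,\chi\eta^a) \ne 0$.
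\end{proof}

\begin{lemma}\label{lem:local}
A character $\chi \in X(F)$ is a $p$-th power if $\chi_v$ is trivial on $\mu_p(F_v)$ for every place $v$.
\end{lemma}

\begin{proof}
By Pontryagin duality, it suffices to show that $\chi$ kills the $p$-torsion of $\AA_F^\times/F^\times$. Let $y$ be an id\`ele with $y^p \in F^\times$. By Theorem \ref{thm:GW}(i), $y^p = z^p$ for some $z \in F^\times$. Then $y/z \in \prod_v \mu_p(F_v)$, so $\chi(y) = 1$.
\end{proof}

\subsection{Totally even characters}

\begin{proposition}\label{prop:even}
If $\eta$ is totally even, which is automatic for $p$ odd, then $p\cdot d(K/F) \in \cB^\circ$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the set of finite places where $\eta$ ramifies. If $\Sigma$ is empty, then $\eta$ is a $p$-th power by Lemma \ref{lem:local}, and we are done. Otherwise, Theorem \ref{thm:GW}(ii) gives a character $\omega$ of order $p^2$ whose components at $\Sigma$ are unramified of order $p^2$. Let $F'$ be the extension cut out by $\omega^p$. The places of $\Sigma$ are inert in $F'$, so $F' \ne K$.

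We claim that $\eta_{F'}$ is a $p$-th power. The condition of Lemma \ref{lem:local} is clear at the infinite places, and at the finite places not above $\Sigma$. If $w$ lies above $v \in \Sigma$, then $[F'_w:F_v] = p$, while $[F_v(\mu_p):F_v]$ divides $p-1$. So any $\zeta \in \mu_p(F'_w)$ lies in $F_v$, and its norm is $\zeta^p = 1$. This proves the claim.

Let $K' = KF'$. The extensions $F'/F$, $K'/K$ and $K'/F'$ are cut out by $\omega^p$, $\omega_K^p$ and $\eta_{F'}$, so Proposition \ref{prop:power} applies to all three. We conclude using the identity
\[ d(K'/K) + p\,d(K/F) = [K'] - p^2[F] = d(K'/F') + p\,d(F'/F). \qedhere \]
\end{proof}

\subsection{Ramification at the real places}

\begin{proposition}\label{prop:quad}
If $p=2$, then $4\cdot d(K/F) \in \cB^\circ$.
\end{proposition}

\begin{proof}
We may suppose that $\eta$ is not totally even. By Theorem \ref{thm:FH}, we can find $\chi$ of signature $\epsilon$ and of order divisible by 3 with $L(f/F,\chi) \ne 0$. A second application gives a quadratic character $\eta'$ with $\sgn\eta' = \sgn\eta$ and $L(f/F,\chi\eta') \ne 0$. If $K'$ is the field cut out by $\eta'$, then $d(K'/F) \in \cB^\circ$.

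If $K' = K$ we are done. Otherwise let $M = KK'$. Both $M/K$ and $M/K'$ are cut out by pullbacks of $\eta\eta'$, which is totally even. So $2d(M/K)$ and $2d(M/K')$ lie in $\cB^\circ$, by Proposition \ref{prop:even}. Finally, we have
\[ d(M/K) + 2\,d(K/F) = d(M/K') + 2\,d(K'/F), \]
and the result follows on multiplying by 2.
\end{proof}

\section{Congruences with forms of higher weight}\label{sect:cong}

\subsection{Ordinary families}

Let $S$ be a finite set of primes containing the divisors of $N$. We say that $(K,\chi)$ is \emph{unramified outside $S$} if $\Ind_K^\QQ\chi$ is. Let $\ell \ge 5$ be a prime outside $S$ at which $E$ is ordinary, and fix an isomorphism $\CC \cong \overline{\QQ}_\ell$. All limits in this section and the next are $\ell$-adic. For an ordinary newform $g$ of level $N$ and weight $k$, let $\alpha(g)$ and $\beta(g)$ be the unit and non-unit roots of $X^2 - a_\ell(g)X + \ell^{k-1}$.

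Hida's ordinary Hecke algebra is \'etale over weight space at the point defined by $f$, whose residue field is $\QQ_\ell$; see \cite{Hi86} and \cite[\S2]{GS}. Hence there is a sequence $(f_j)_{j\ge1}$ of ordinary newforms of level $N$ and trivial character, with coefficients in $\ZZ_\ell$ and weights $k_j \ge 6$, such that
\[ k_j \equiv 2 \bmod (\ell-1)\ell^j, \qquad \alpha(f_j) \to \alpha(f), \qquad a_q(f_j) \to a_q(f) \text{ for all primes } q \ne \ell. \]
Only finitely many imaginary quadratic fields are unramified outside $N$, and each has an inert prime $q \nmid N\ell$ with $a_q(f) \ne 0$. So we may assume that no $f_j$ has complex multiplication.

For $g \in \{f,f_1,f_2,\dots\}$ and $(K,\chi)$ unramified outside $S$, we define
\[ L^*(g/K,\chi) = L^S(g/K,\chi,1)\prod_{w\mid\ell}\Big(1 - \chi(w)\big(\beta(g)/\ell\big)^{\deg w}\Big), \]
where $L^S$ omits the Euler factors above $S$. The factor by which $L^*$ differs from $L$ has the following properties.
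\begin{itemize}
\item It is non-zero, since the inverse roots at a place of norm $q$ have complex absolute value $q^{(k-1)/2}$ or $q^{(k-2)/2}$, and $k \notin \{3,4\}$.
\item It is a multiplicative function of $\Ind_K^\QQ\chi$. So $L^*(g,x) = 1$ for $x \in \cR$, whenever this is defined.
\item It is equivariant under $\Gal(\overline{\QQ}_\ell/\QQ_\ell)$, since $\beta(g)$ and the coefficients of $g$ lie in $\QQ_\ell$. So $L^*$ satisfies \eqref{eq:hida} for $\sigma$ in this subgroup of $\Aut(\CC)$.
\end{itemize}

The goal of this section is the following result.

\begin{proposition}\label{prop:cont}
Let $(K,\chi)$ and $(K,\chi')$ be unramified outside $S$, with the same signature $\epsilon$, and suppose $L(f/K,\chi') \ne 0$. Then
\[ \lim_{j\to\infty}\frac{L^*(f_j/K,\chi)}{L^*(f_j/K,\chi')} = \frac{L^*(f/K,\chi)}{L^*(f/K,\chi')}. \]
\end{proposition}

\subsection{Coefficient modules}

Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\QQ_\ell$, independent of $j$. Let $\Delta \subset \GL_2(K\otimes\QQ_\ell)$ be the monoid of integral matrices $\gamma = \stbt abcd$ with $\ell \mid c$ and $d$ a unit. Consider polynomials over $\cO$ in variables $z_\iota$ indexed by the embeddings $\iota$ of $K$, of degree at most $k-2$ in each variable. The monoid $\Delta$ acts on these on the right, by
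\[ (P|\gamma)(z) = \prod_\iota (c^\iota z_\iota + d^\iota)^{k-2}\cdot P\left(\Big(\frac{a^\iota z_\iota + b^\iota}{c^\iota z_\iota + d^\iota}\Big)_\iota\right). \]
Let $D_k$ be the $\cO$-linear dual, with the left action $(\gamma\mu)(P) = \mu(P|\gamma)$. Thus $D_2$ is the trivial module $\cO$.

\begin{lemma}\label{lem:coeff}
For $m \le j$, the map $D_{k_j}/\ell^m \to \cO/\ell^m$ given by $\mu \mapsto \mu(1)$ is $\Delta$-equivariant, and its kernel is killed by $\diag(\ell^m,1)$.
\end{lemma}

\begin{proof}
The polynomial $\prod_\iota(c^\iota z_\iota + d^\iota)$ is congruent modulo $\ell$ to the norm of $d$, which lies in $\ZZ_\ell^\times$. So its $(k_j-2)$-th power is 1 modulo $\ell^m$, giving the first claim. For $\gamma = \diag(\ell^m,1)$ we have $(\gamma\mu)(P) = \mu(P(\ell^mz)) \equiv P(0)\mu(1) \bmod \ell^m$, giving the second.
\end{proof}

\subsection{Cohomology}

Write $K_S = \prod_{q\in S}K\otimes\QQ_q$. Let $\fm$ be the ideal of the integers of $K_S$ generated by a large power of $\prod_{q\in S}q$, and let $U_S \subset \GL_2(K_S)$ be the principal congruence subgroup of level $\fm$. We take $\fm$ deep enough that:
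\begin{itemize}
\item $U_S$ is neat, and $\chi,\chi'$ are trivial on $1+\fm$;
\item the $S$-component of every $\Pi_{f_j,K}$ has non-zero $U_S$-invariants;
\item the $S$-component of $\Pi_{f,K}$ has a $U_S$-invariant Whittaker function $W$ with $W(1) \ne 0$.
\end{itemize}
The second condition can be met because the $f_j$ all have level $N$, so their base changes to $K$ have bounded conductor. Whittaker models are taken with respect to the standard character $\psi$ of $\AA_K/K$.

Let $U$ be the product of $U_S$, the upper-triangular Iwahori subgroups above $\ell$, and the standard maximal compact subgroups elsewhere. Let $C_\infty$ be the product of the centre of $\GL_2(K\otimes\RR)$ with its standard maximal connected compact subgroup. We set
\[ Y = \GL_2(K)\backslash\GL_2(\AA_K)/UC_\infty, \qquad b = r_1(K) + r_2(K). \]
For $k$ even, the central global units act trivially on $D_k$, which therefore defines a local system on $Y$. The groups $H^*_c(Y,D_k)$ are finitely generated over $\cO$.

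Two commuting $\cO$-algebras act on these groups. The first is the Hecke algebra $\cH_S$ of $(\GL_2(K_S),U_S)$. The second is the commutative algebra $\TT$ generated by the spherical Hecke operators away from $S$ and $\ell$, the operators $U_w = [U\diag(\varpi_w,1)U]$ for $w\mid\ell$, and the component group of $\GL_2(K\otimes\RR)$. We take $\varpi_w = \ell$, and put $U_\ell = \prod_{w\mid\ell}U_w$.

Let $g \in \{f,f_1,f_2,\dots\}$ have weight $k$, and put $\Pi = \Pi_{g,K}\otimes|\det|^{1-k/2}$. Let $\lambda_g: \TT \to \cO$ be the character given by the spherical eigenvalues of $\Pi$, by $U_w \mapsto \alpha(g)^{\deg w}$, and by $\epsilon$ on the component group. Then $\lambda_{f_j}(T) \to \lambda_f(T)$ for every $T \in \TT$.

Let $H[g]$ be the generalised $\lambda_g$-eigenspace in $H^b_c(Y,D_k)[1/\ell]$. By the Eichler--Shimura--Harder isomorphism \cite{Har,Hi94} and strong multiplicity one, $\TT$ acts on $H[g]$ through $\lambda_g$, and
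\begin{equation}\label{eq:ES}
 H[g]\otimes\CC \cong \Pi_S^{U_S} \quad\text{as $\cH_S$-modules}.
\end{equation}
Here we use that the eigenvalues of a cuspidal representation do not occur in the boundary or residual cohomology, that each signature occurs once in the relative Lie algebra cohomology in degree $b$, and that the two eigenvalues of $U_w$ are distinct.

\subsection{Evaluation maps}

Put $n(x) = \stbt 1x01$, and let $\fd$ be the different of $K_S$. For a $U_S$-invariant Whittaker function $W$, the function $y \mapsto W(\diag(y,1))$ is supported in $\fm^{-1}\fd^{-1}$. The finite group $\fm^{-1}\fd^{-1}/\fm$ has order prime to $\ell$. By Fourier inversion on this group, we can choose finitely many $x \in K_S$ and $c_x \in \cO$ such that $\sum_x c_x\psi(xy) = \mathbf{1}_{1+\fm}(y)$ for $y \in \fm^{-1}\fd^{-1}$. Then every such $W$ satisfies
\begin{equation}\label{eq:kirillov}
 \sum_x c_x\,W\big(\diag(y,1)n(x)\big) = W(1)\,\mathbf{1}_{1+\fm}(y).
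\end{equation}

Let $V \subset \widehat{\cO}_K^\times$ be an open subgroup, maximal away from $S$, with $n(-x)\diag(V,1)n(x) \subset U$ for all of these $x$. Let $Z = K^\times\backslash\AA_K^\times/V(S^1)^{r_2}$. This is a manifold of dimension $b$, which we give a translation-invariant orientation, and $y \mapsto \diag(y,1)n(x)$ defines a proper map $i_x: Z \to Y$. The matrices $\diag(y,1)$ fix the polynomial 1, so $\mu \mapsto \mu(1)$ defines a map of local systems $i_x^*D_k \to \cO$. For $\xi \in \{\chi,\chi'\}$ we set
\[ \ev_\xi: H^b_c(Y,D_k) \to \cO, \qquad \ev_\xi(\phi) = \sum_x c_x\int_Z \xi\cdot(i_x^*\phi)(1). \]
The same formula defines $\ev_\xi$ on cohomology with coefficients modulo $\ell^m$.

\begin{lemma}\label{lem:eval}
There is a constant $c(g) \in \CC$, the same for $\xi = \chi$ and $\xi = \chi'$, such that
\[ \ev_\xi(\phi) = c(g)\,W_\phi(1)\,L^*(g/K,\xi) \qquad\text{for all } \phi \in H[g], \]
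where $W_\phi$ is the Whittaker function corresponding to $\phi$ under \eqref{eq:ES}. Moreover, $c(f) \ne 0$.
\end{lemma}

\begin{proof}
Represent $\phi$ by a cuspidal differential form. As in \cite{Hi94}, the pairing with $Z$ is then a Hecke integral: $\ev_\xi(\phi)$ is the value at $s=1$ of
\[ \sum_x c_x\int_{K^\times\backslash\AA_K^\times}\varphi\big(\diag(y,1)n(x)\big)\,\xi(y)\,|y|^{s-1}\,\mathrm{d}^\times y. \]
Here $\varphi \in \Pi$ has component $W_\phi$ at $S$, is the normalised ordinary $U_w$-eigenvector at each $w\mid\ell$, and is spherical at the other finite places. Its archimedean component depends only on $g$ and $\epsilon$.

We unfold the integral. By \eqref{eq:kirillov}, the factor at $S$ is $W_\phi(1)\operatorname{vol}(1+\fm)$. The factor at $w\mid\ell$ is $(1-\xi(w)(\alpha(g)\ell^{-s})^{\deg w})^{-1}$, and the other finite places give the usual Euler factors. So the product over the finite places outside $S$ continues to an entire function whose value at 1 is $L^*(g/K,\xi)$.

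The archimedean factor depends on $\xi$ only through $\epsilon$. It is an entire multiple of $\Gamma(s)^{[K:\QQ]}$, so it is finite at $s=1$. For $k=2$ its value there is a non-zero multiple of a product of the positive integrals $\int_0^\infty e^{-2\pi y}\,\mathrm{d}y$ and $\int_0^\infty yK_0(4\pi y)\,\mathrm{d}y$, by the computation in \cite{Hi94}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cont}}

For $m \le j$, let $\red_m$ denote both the map $H^b_c(Y,D_{k_j}) \to H^b_c(Y,\cO/\ell^m)$ given by Lemma \ref{lem:coeff} and the reduction map on $H^b_c(Y,\cO)$. These maps commute with $\TT$, $\cH_S$ and the $\ev_\xi$.

\emph{Step 1: a Hecke operator isolating $f$.} Choose $T_0 \in \TT$ with $\lambda_f(T_0) \ne 0$ which maps $H^b_c(Y,\cO)[1/\ell]$ into $H[f]$. Let $\ell^e$ kill the torsion of $H^b_c(Y,\cO)$ and of $H^{b+1}_c(Y,\cO)$. Then $\Lambda = \ell^eT_0H^b_c(Y,\cO)$ is torsion-free, and is a lattice in $H[f]$. Put $T = \ell^{2e}T_0$. The exact sequence
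\[ H^b_c(Y,\cO) \to H^b_c(Y,\cO/\ell^m) \to H^{b+1}_c(Y,\cO)[\ell^m] \]
shows that $T\cdot H^b_c(Y,\cO/\ell^m) \subset \red_m(\Lambda)$ for every $m$.

Since $H[f_j] \ne 0$, we may choose $\phi_j \in H^b_c(Y,D_{k_j})$ whose image modulo torsion is primitive and lies in $H[f_j]$. There is then a class $\phi_j' \in \Lambda$ with
\begin{equation}\label{eq:congruence}
 \red_j(T\phi_j) = \red_j(\phi_j').
\end{equation}

\emph{Step 2: the $\phi_j'$ stay away from zero.} Fix $m$ with $\ell^m \nmid \lambda_f(T)$, and let $j \ge m$ be large enough that $\ell^m \nmid \lambda_{f_j}(T)$. Suppose that $\phi_j' \in \ell^m\Lambda$. Then $\red_m(T\phi_j) = 0$, so the image of $T\phi_j$ in $H^b_c(Y,D_{k_j}/\ell^m)$ comes from the cohomology of the kernel in Lemma \ref{lem:coeff}. That group is killed by $U_\ell^m = [U\diag(\ell^m,1)U]$. Therefore
\[ U_\ell^mT\phi_j \in \ell^mH^b_c(Y,D_{k_j}). \]
Modulo torsion, the left side is a unit multiple of $\lambda_{f_j}(T)\phi_j$. This contradicts the primitivity of $\phi_j$. So $\phi_j' \notin \ell^m\Lambda$ for all large $j$.

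\emph{Step 3: evaluation.} By Lemma \ref{lem:eval} and our choice of $\fm$, the functional $\ev_{\chi'}$ is non-zero on $H[f]$. This is an irreducible module over $\cH_S[1/\ell]$, so there are finitely many $t \in \cH_S$ such that the functionals $\ev_{\chi'}\circ\, t$ have trivial common kernel on $H[f]$. As $\Lambda\smallsetminus\ell^m\Lambda$ is compact, we can find an integer $m'$ and elements $t_j \in \cH_S$ with $\ell^{m'} \nmid \ev_{\chi'}(t_j\phi_j')$ for all large $j$.

From \eqref{eq:congruence} we have $\ev_\xi(t_jT\phi_j) \equiv \ev_\xi(t_j\phi_j') \bmod \ell^j$ for $\xi \in \{\chi,\chi'\}$. Hence, for large $j$,
\[ \frac{\ev_\chi(t_jT\phi_j)}{\ev_{\chi'}(t_jT\phi_j)} - \frac{\ev_\chi(t_j\phi_j')}{\ev_{\chi'}(t_j\phi_j')} \in \ell^{j-2m'}\cO. \]
Modulo torsion, $t_jT\phi_j$ lies in $H[f_j]$ and $t_j\phi_j'$ lies in $H[f]$. By Lemma \ref{lem:eval}, the two fractions are the ratios of $L^*$-values for $f_j$ and for $f$ respectively. \qed

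\section{Extracting roots}\label{sect:roots}

\begin{theorem}\label{thm:roots}
Let $x \in \cR$. Suppose that $n\cdot\sgn x \in \cB^\circ$ for some $n \ge 1$ not divisible by $8$. Then $\Omega(x) \in \QQ^\times$.
\end{theorem}

\begin{proof}
Put $\omega = \Omega(x)$. By Lemma \ref{lem:rel}, $\omega$ is real and $r = \omega^n$ is rational. Choose $y \in \cA^\circ$ with $\sgn y = \sgn x$, and $z \in \cR\cap\cA^\circ$ with $\sgn z = n\sgn x$. Let $S$ be a finite set of primes, containing the divisors of $N$, outside which all the pairs occurring in $y$ and $z$ are unramified. Let $\ell$ and $(f_j)$ be as in \S\ref{sect:cong}. We claim that $r$ is an $n$-th power in $\QQ_\ell$.

For $y' \in \cA^\circ$ unramified outside $S$, put
\[ u_j(y') = L^*(f_j,y')/L^*(f,y') \in \CC^\times \cong \overline{\QQ}_\ell^\times. \]
If $\sgn y' = 0$, then $y'$ is a sum of differences $(K,\chi) - (K,\chi')$ of pairs in $\cA^\circ$ with the same signature. In this case $u_j(y') \to 1$, by Proposition \ref{prop:cont}. Since $u_j(z) = 1$, we deduce that
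\[ u_j(y)^n = u_j(ny - z) \to 1. \]
After passing to a subsequence, we may suppose that $u_j(y)$ converges to an $n$-th root of unity $\zeta$.

Let $\sigma \in \Gal(\overline{\QQ}_\ell/\QQ_\ell)$. As $\sgn(y^\sigma - y) = 0$, we also have $u_j(y^\sigma) \to \zeta$. By Lemma \ref{lem:rel}(ii), the period $\Omega_{f_j}(y) = \Omega_{f_j}(x)$ lies in $\QQ(f_j) \subset \QQ_\ell$, so it is fixed by $\sigma$. Thus \eqref{eq:hida} gives
\[ \sigma\big(L^*(f_j,y)\big) = e_\sigma(\nu_y)\,L^*(f_j,y^\sigma), \qquad \sigma\big(L^*(f,y)/\omega\big) = e_\sigma(\nu_y)\,L^*(f,y^\sigma)/\omega. \]
Dividing, we obtain $\sigma(\omega\,u_j(y)) = \omega\,u_j(y^\sigma)$. Since $\sigma$ is continuous, it follows that $\sigma(\omega\zeta) = \omega\zeta$. So $\omega\zeta \in \QQ_\ell$, and $r = (\omega\zeta)^n$, proving the claim.

The ordinary primes of $E$ have density one \cite{Ser}. By Chebotarev's theorem, the set of primes $\ell$ for which $X^n - r$ has no root in $\QQ_\ell$ is either finite or of positive density, so it is finite. Theorem \ref{thm:GW}(i) now shows that $r = r_0^n$ with $r_0 \in \QQ^\times$. As $\omega$ is real, $\omega = \pm r_0$.
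\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:periods}]
The element $d(K/F,\epsilon)$ lies in $\sgn(\cR)$. By Propositions \ref{prop:even} and \ref{prop:quad}, we may apply Theorem \ref{thm:roots} with $n=p$ if $p$ is odd, and with $n=4$ if $p=2$.
\end{proof}

\section{Totally real base fields}

In this section we treat Galois extensions of totally real fields which need not be solvable. It is not needed for cyclic towers over $\QQ$. We write $\sim$ for equality modulo $\QQ^\times$, and let $S$ be any finite set of primes containing the divisors of $N$.

\begin{lemma}\label{lem:adjoint}
If $F$ is totally real of degree $d$, then $\Omega(F(i))^2 \sim \pi^{-2d}L^S(\Pi_{f,F},\Ad,1)^2$.
\end{lemma}

\begin{proof}
Let $\langle f_F,f_F\rangle$ be the Petersson norm of the Hilbert newform generating $\Pi_{f,F}$, normalised as in \cite{Sh78}. For $\chi \in X(F(i))$, the function $L(f/F(i),\chi,s)$ is the Rankin convolution of $f_F$ with a form of weight one, up to finitely many Euler factors. Shimura's theorem \cite[Theorem 4.2]{Sh78}, recalled in \cite[\S2]{BD}, says that \eqref{eq:hida} holds for these values with the period $(2i)^d\pi^{3d}\langle f_F,f_F\rangle$. So this number represents $\Omega(F(i))$ modulo $\QQ^\times$.

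On the other hand, $\pi^{4d}\langle f_F,f_F\rangle/L^S(\Pi_{f,F},\Ad,1)$ has non-zero rational square. This follows from the Rankin--Selberg residue formula \cite[Proposition 4.13]{Sh78}, the class number formula, and the Siegel--Klingen relation $\zeta_F(2) \sim \pi^{2d}\sqrt{d_F}$.
\end{proof}

\begin{proposition}\label{prop:totreal}
If $M/F$ is a Galois extension of totally real fields, then $\Omega(M(i)) \sim \Omega(F(i))^{[M:F]}$.
\end{proposition}

\begin{proof}
Let $G = \Gal(M/F)$. For every solvable subgroup $H$, Theorem \ref{thm:periods} gives $\Omega(M(i)) \sim \Omega(M^H(i))^{|H|}$. So we may suppose that $G$ is not solvable. Then $|G|$ is even, by the Feit--Thompson theorem.

By Solomon's induction theorem \cite[Theorem 8.10]{Isa}, we can write $1 = \sum_H n_H\Ind_H^G1$ with $H$ solvable and $n_H \in \ZZ$. In particular $\sum_H n_H[G:H] = 1$. The corresponding identity of adjoint $L$-functions, together with Lemma \ref{lem:adjoint}, gives
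\[ \Omega(F(i))^2 \sim \prod_H \Omega(M^H(i))^{2n_H}. \]
Raising this to the power $|G|/2$, we find $\Omega(F(i))^{|G|} \sim \prod_H\Omega(M(i))^{n_H[G:H]} = \Omega(M(i))$.
\end{proof}

\section{Comparison with the N\'eron periods}

\subsection{The period ratio}

Let $\delta: \cB \to \CC^\times/\QQ^\times$ be the homomorphism given by
\[ \delta(K,\epsilon) = \Omega(K,\epsilon)\big/(\Omega^+)^{d^+}(\Omega^-)^{d^-}, \]
where $d^\pm = d^\pm(\Ind_K^\QQ\chi)$ for any $\chi$ of signature $\epsilon$. By \eqref{eq:hida}, Conjecture \ref{conj} holds for all such $\Ind_K^\QQ\chi$ if $\delta(K,\epsilon) = 1$. Likewise, the conclusion of Theorem \ref{thm:alg} holds for them if $\delta(K,\epsilon)^n = 1$.

The case of Dirichlet twists gives $\delta(\QQ,\pm) = 1$. The functions $d^\pm$ vanish on $\cR$, so $\delta$ is trivial on $\cB^\circ$, and Theorem \ref{thm:periods} becomes
\begin{equation}\label{eq:step}
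 \delta(K,\epsilon_K) = \prod_{a\in\ZZ/p}\delta(F,\epsilon\cdot\sgn\eta^a).
\end{equation}

\subsection{Other signatures}\label{sect:signs}

Equation \eqref{eq:step} only concerns the signatures of $K$ which are pulled back from $F$. The next two lemmas treat the others.

\begin{lemma}\label{lem:quadsigns}
Let $F$ be admissible and $K/F$ quadratic. Then every $\delta(K,\epsilon)$ is a product of two values of $\delta(F,-)$.
\end{lemma}

\begin{proof}
By \eqref{eq:step}, we may suppose that $\epsilon$ takes different values at the two places above some real place of $F$. Choose $\theta \in X(F)$ of order 3. By Theorem \ref{thm:FH}, there is a quadratic $\kappa \in X(K)$ of signature $\epsilon$ with $L(f/K,\theta_K\kappa) \ne 0$. The representation $\rho_0 = \Ind_K^F\kappa$ is self-dual. Our assumption on $\epsilon$ implies that it is irreducible, and that $\det\rho_0$ is non-trivial.

Since $\rho_0\otimes\det\rho_0 \cong \rho_0$, we can write $\rho_0 = \Ind_{K'}^F\kappa'$, where $K'$ is the quadratic extension cut out by $\det\rho_0$. If a real place of $F$ splits in $K'$, then its complex conjugation has determinant 1 on $\rho_0$, and so acts as a scalar. Thus $\sgn\kappa'$ is pulled back from $F$. Now $(K,\theta_K\kappa) - (K',\theta_{K'}\kappa')$ lies in $\cR\cap\cA^\circ$. Hence $\delta(K,\epsilon) = \delta(K',\sgn\kappa')$, and we apply \eqref{eq:step} to $K'/F$.
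\end{proof}

\begin{lemma}\label{lem:oddsigns}
Let $F$ be admissible and $K/F$ cyclic of odd prime degree $p$. If all values of $\delta(F,-)$ have finite order, then so do all values of $\delta(K,-)$.
\end{lemma}

\begin{proof}
Write $+$ for the trivial signature, and $s_w$ for the signature which is $-1$ exactly at $w$. Let $w \ne w'$ be real places of $K$, and choose a quadratic extension of $K$ in which these are the only real places that ramify. For any $\epsilon$, the signatures $\epsilon$ and $\epsilon s_w$ have the same pullback to this extension. So \eqref{eq:step} gives
\[ \delta(K,\epsilon)\,\delta(K,\epsilon s_ws_{w'}) = \delta(K,\epsilon s_w)\,\delta(K,\epsilon s_{w'}). \]
By induction on the number of minus signs, it follows that
\[ \delta(K,\epsilon) = \delta(K,+)\prod_{\epsilon_w=-1}A_w, \qquad A_w = \delta(K,s_w)/\delta(K,+). \]
Characters of $K$ which are conjugate under $\Gal(K/F)$ have the same induction to $\QQ$. So $\delta(K,-)$ is invariant under this group, and $A_w$ depends only on the place $v$ of $F$ below $w$. Applying \eqref{eq:step} to $+$ and to $s_v$, we obtain $\delta(K,+) = \delta(F,+)^p$ and $A_w^p = (\delta(F,s_v)/\delta(F,+))^p$.
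\end{proof}

\subsection{Totally imaginary fields}

\begin{lemma}\label{lem:imag}
Let $K$ be a totally imaginary cyclic tower over a totally real field $F$. Then $\delta(K)$ has finite order, and it is trivial if $F/\QQ$ is Galois.
\end{lemma}

\begin{proof}
Let $K_1$ be the first totally imaginary field in the tower, and $K_0$ the preceding one. Both $K_1/K_0$ and $K_0(i)/K_0$ are quadratic and ramified at every real place. So \eqref{eq:step} gives
\[ \delta(K_1) = \delta(K_0,+)\,\delta(K_0,-) = \delta(K_0(i)). \]
The extensions $K/K_1$ and $K_0(i)/F(i)$ are cyclic towers of totally imaginary fields. Hence $\delta(K)$ is a power of $\delta(F(i))$.

We have $\delta(\QQ(i)) = \delta(\QQ,+)\delta(\QQ,-) = 1$. Let $M$ be the Galois closure of $F$. Applying Proposition \ref{prop:totreal} to $M/F$ and to $M/\QQ$, we find
\[ \delta(F(i))^{[M:F]} = \delta(M(i)) = \delta(\QQ(i))^{[M:\QQ]} = 1. \qedhere \]
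\end{proof}

\subsection{Conclusions}

Every irreducible representation of a finite nilpotent group is induced from a character of a subgroup, and every subgroup of such a group is subnormal. So an Artin representation of $G_K$ with nilpotent image is a sum of representations induced from characters of cyclic towers over $K$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (b) follows from this observation and Lemma \ref{lem:imag}. In part (c), every step of the tower is cut out by a totally even character, so \eqref{eq:step} gives $\delta(K,\pm) = \delta(\QQ,\pm)^{[K:\QQ]} = 1$.

For (a), we may suppose that $\rho$ is irreducible. Its image is the product of a 2-group and a nilpotent group of odd order. So $\rho = \Ind_F^\QQ\chi\otimes\Ind_{F'}^\QQ\chi'$, where $F$ is a tower of quadratic extensions of $\QQ$, $F'$ is a cyclic tower of odd degree, and $\chi'$ has odd order. With $K = FF'$ we have $\rho = \Ind_K^\QQ(\chi_K\chi'_K)$.

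By Lemma \ref{lem:quadsigns} and induction, $\delta(F,\epsilon) = 1$ for every $\epsilon$. The extension $K/F$ is a cyclic tower, and the signature of $\chi_K\chi'_K$ is the pullback of $\sgn\chi$. Since every step of $K/F$ has odd degree, \eqref{eq:step} gives $\delta(K,\sgn(\chi_K\chi'_K)) = \delta(F,\sgn\chi)^{[K:F]} = 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
There are finitely many signatures, so it suffices to show that each $\delta(K,\epsilon)$ has finite order. For a cyclic tower over $\QQ$ this follows by induction from Lemmas \ref{lem:quadsigns} and \ref{lem:oddsigns}. For a totally imaginary admissible field it is Lemma \ref{lem:imag}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bsd}]
The field $K$ is a cyclic tower over $\QQ$, and it is either totally real or totally imaginary. So $\cL(E,\Ind_K^\QQ1) \in \QQ$, by Theorem \ref{thm:main}. The Gauss sum of $\det\Ind_K^\QQ1$ is a rational multiple of $\sqrt{d_K}$, and $d_K$ has sign $(-1)^{r_2}$. The resulting factor $i^{r_2}$ cancels, up to sign, against that in $(\Omega^-)^{r_2}$.
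\end{proof}

\end{document}
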